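\documentclass{article}
\usepackage{amsmath, amssymb, amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\OO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\title{Resolutions of large sets of fat points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study the ideal of $r$ general points of multiplicity $m$ in $\PP^n$, where $r$ is any fixed number above a bound depending only on $n$, and $m$ is large. We prove that these fat points impose conditions of maximal rank on all twisted bundles of differential forms, with at most one exception. The exception can occur only when an explicit real number is close to an integer. If $r$ is not an $n$-th power, we deduce Iarrobino's conjecture on the Hilbert function and the fat point version of the minimal resolution conjecture for a set of multiplicities of density $1-O(r^{-1+1/n})$. For these multiplicities we obtain closed formulas for all the graded Betti numbers.
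\end{abstract}

\section{Introduction}

Francisco \cite{Francisco} showed that the ideal of at most $n+1$ general fat points in $\PP^n$ is componentwise linear, and he used this to determine its graded Betti numbers. Those ideals are monomial. We consider the opposite situation, in which there are many points and even the Hilbert function is a matter of conjecture.

Let $n\ge2$ and $R=\CC[x_0,\dots,x_n]$. Throughout, $I=\mathfrak p_1^m\cap\dots\cap\mathfrak p_r^m$ is the ideal of a scheme $Z$ of $r$ general points of multiplicity $m$. The length of $Z$ is $\ell=r\binom{m+n-1}{n}$. Write $a_+=\max(a,0)$. For large $r$, Iarrobino \cite{Iarrobino} conjectured that
\begin{equation}\label{e:hf}
\dim I_d=\left(\tbinom{d+n}{n}-\ell\right)_+\qquad\text{for all }d\ge0.
\end{equation}
There is a corresponding prediction for the resolution. Let $\alpha$ be the least $d\ge 0$ with $\binom{d+n}{n}>\ell$, and put
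\[ b_p=\binom{\alpha+n}{n-p}\binom{\alpha+p-1}{p}-\binom np\ell\qquad(0\le p\le n).\]
The prediction is that
\begin{equation}\label{e:betti}
\beta_{p+1,\alpha+p}(R/I)=(b_p)_+,\qquad \beta_{p,\alpha+p}(R/I)=(-b_p)_+,
\end{equation}
and that the only other nonzero Betti number is $\beta_{00}=1$.

For $m=1$, (\ref{e:betti}) is Lorenzini's minimal resolution conjecture \cite{Lorenzini}. It fails for some small $r$ \cite{EPSW}, and Hirschowitz and Simpson proved it for large $r$ \cite{HS}. For fat points in the plane it is a conjecture of Harbourne \cite{Harbourne}. See \cite{HHF} for results on even squares $r$ and conditional results for other $r$, and \cite{BI} for $m\le3$. Alexander and Hirschowitz proved (\ref{e:hf}) when $r$ is large in terms of $m$ \cite{AH}, and Evain treated the case $r=s^n$ \cite{Evain}.

When $r$ is fixed and $m$ grows, (\ref{e:hf}) is a strong form of Nagata's conjecture. OpenAI recently proved Nagata's conjecture \cite{OpenAI} and its analogue for Seshadri constants at many points in any dimension; see the accounts of Tevelev \cite{Tevelev} and Ito \cite{Ito}. These results give the leading term $r^{1/n}m$ of the initial degree of $I$. The shape of the resolution, however, depends on the fractional part of
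\[ \delta=r^{1/n}\left(m+\frac{n-1}2\right)-\frac{n+1}2 .\]
We prove (\ref{e:hf}) and (\ref{e:betti}) for every $r\ge r_0(n)$ and every large $m$ for which $n\delta$ is not within $O(r^{-1+1/n})$ of an integer. For the remaining large $m$ we do not prove the conjectures in full, but we show that (\ref{e:hf}) fails in at most one degree.

In Section 2 we replace the sections of $\Omega^p(d)$ by $\binom np$ copies of one space of monomials, and we adjust the shape of that space with the theta function method of \cite{OpenAI}. Section 3 gives a way to cut fat points into pieces, some of them very thin. In Section 4 we use about $\log r$ thin pieces to absorb the errors made in Section 2, and we obtain our main result, Theorem~\ref{main}. Section 5 derives the Hilbert function and the Betti numbers, and Section 6 describes what is left open.

Constants in $O(\cdot)$ depend only on $n$, and those in $O_r(\cdot)$ may also depend on $r$. We always take $r$ large in terms of $n$, and then $m$ large in terms of $n$ and $r$. A quantity is \emph{moderate} if its absolute value is at most $r^{O(1)}$.

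\section{Reduction to monomials}

Let $V$ be a finite-dimensional space of holomorphic functions, possibly vector-valued, on a connected $n$-dimensional manifold. We write $h(V)$ for the least dimension of the subspace vanishing to order at least $m$ at $r$ distinct points. The minimum is attained at general points and can be computed on any nonempty open set. It is unchanged by changes of coordinates or of frame. If bases of spaces $V_t$ converge to a basis of $V_0$, then $h(V_t)\le h(V_0)$ for small $t$. In particular, rescaling coordinates shows that $h$ does not decrease when we pass to initial terms.

We identify a finite set $S\subset\ZZ^n$ with the span of the corresponding Laurent monomials. To \emph{compress} $S$ along a coordinate, we replace the $k$ points of $S$ on each line in that direction by the points with coordinate $0,\dots,k-1$. Compression does not decrease $h$. Indeed, by the Vandermonde determinant, the span of $k$ distinct powers of $1+ty$ tends to the span of $1,y,\dots,y^{k-1}$ as $t\to0$.

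Let $\Delta(A_1,\dots,A_n)$ be the simplex with vertices $0,A_1e_1,\dots,A_ne_n$.

\begin{definition}
A set $S\subset\ZZ^n$ \textbf{approximates} a simplex $K$ if $S$ and $K\cap\ZZ^n$ differ only at moderate distance from the boundary of $K$.
\end{definition}

All our simplices have inradius at least $mr^{-O(1)}$ and diameter at most $mr^{O(1)}$. The definition therefore says that $S$ lies between the sets of lattice points of the dilates of $K$ about its barycenter by $1\pm c/m$, with $c$ moderate. A chord in a coordinate direction contains as many lattice points as its length, with error at most one. Hence the compression of $S$ approximates the compression of $K$, obtained by sliding its chords to the coordinate hyperplane, whenever the latter is a simplex. If $K=\Delta(A_1,\dots,A_n)$, then after compressing along each coordinate we may assume that
\begin{equation}\label{e:sandwich}
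(1-c/m)K\cap\ZZ^n\subset S\subset(1+c/m)K,\qquad c\text{ moderate}.
\end{equation}

Put $E=\Omega^p_{\PP^n}$ and $\rho=\binom np$. We call a sheaf \emph{acyclic} if all of its cohomology vanishes. Acyclic twists of $E$ on curves were used by Farkas, Musta\c t\u a, and Popa \cite{FMP} to resolve sets of points on a curve. We need such a twist on a complete intersection.

\begin{lemma}\label{comb}
Let $C\subset\PP^n$ be the intersection of $n-1$ general hypersurfaces of degree $n$. Then $E|_C\otimes\xi$ is acyclic for some line bundle $\xi$ on $C$.
\end{lemma}

\begin{proof}
A line bundle on a nodal curve comes from a divisor supported at smooth points, so it extends to nearby curves. By semicontinuity we may thus take each hypersurface to be a union of $n$ general hyperplanes. Then $C$ is a nodal union of lines $L_a$, $a\in(\ZZ/n)^{n-1}$, and two lines meet exactly when their indices differ in one coordinate. For each $a$ with $\sum ia_i\equiv0\pmod n$, form the comb $T$ with spine $L_a$ and teeth $L_{a+e_1},\dots,L_{a+e_{n-1}}$. Every line belongs to exactly one comb.

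A general hyperplane $u=0$ meets the spine in a point $P_0$ and the teeth in points $P_1,\dots,P_{n-1}$. These points are independent, because each of the $n-1$ hyperplanes defining the spine omits exactly one tooth. Choose linear forms $u_i$ vanishing at all of the points except $P_i$. The section $u\,du_i-u_i\,du$ of $\Omega^1(2)$ vanishes at $P_k$ for $k\ne i$. These sections give a map
\[ \bigoplus_{i=0}^{n-1}\OO_T(-P_i)\longrightarrow\Omega^1(1)|_T \]
that is an isomorphism where $u\neq0$. Both sides have degree $-1$ on every line, so it is an isomorphism everywhere.

It follows that $E(p)|_T\otimes\OO_T((p-1)P_0)$ is the sum of the line bundles $\OO_T((p-1)P_0-\sum_{i\in J}P_i)$ with $|J|=p$. A section of such a bundle vanishes on the $|J\setminus\{0\}|$ teeth indexed by $J$. The degree on the spine is $|J\setminus\{0\}|-1$, so the section vanishes on the spine, and then on the other teeth. The Euler characteristic is zero, so the bundle is acyclic.

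We now have an acyclic twist $E\otimes\xi'$ on the disjoint union of the combs. The curve $C$ is obtained from this union by identifying pairs of points $Q_i,Q_i'$. Evaluation at the $Q_i$ is bijective on the sections of $E\otimes\xi'(\sum Q_i)$. Trivialize $\xi'(\sum Q_i)$ at all these points. For small $t\ne0$, the square system $s(Q_i)=t\,s(Q_i')$ is nonsingular, and gluing with the scalar $t$ gives $\xi$.
\end{proof}

Fix such a smooth curve $C$. By the lemma, $\nu_k=\chi(E(k)|_C)/\rho$ is an integer, and $\nu_k=n^{n-1}k+O(1)$.

\begin{lemma}\label{point}
There are $k_0$ and $P\in C$ such that $E(k)|_C(-\nu_kP)$ is acyclic for all $k\ge k_0$.
\end{lemma}

\begin{proof}
We may assume that $C$ has positive genus. The line bundles of degree $\deg\xi$ that do not make $E|_C$ acyclic form a proper closed subset $\Theta$ of the Picard variety. Suppose that for infinitely many $k$ we have $\OO_C(k)(-\nu_kP)\in\Theta$ for all $P$.

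The canonical image of $C$ is nondegenerate, and the Jacobian has countably many abelian subvarieties. We can therefore choose a local parametrization $P(z)$ of $C$ such that the derivative $v$ of the Abel--Jacobi map at $z=0$ is tangent to no proper abelian subvariety. Along a subsequence, $\OO_C(k)(-\nu_kP(0))$ converges to a point $a$. Then $\OO_C(k)(-\nu_kP(z/\nu_k))$ converges to $a-zv$ for every $z\in\CC$. Thus $\Theta$ contains a translate of a Zariski dense subgroup, which is impossible.

Each large $k$ therefore excludes only finitely many $P$. We choose $P$ outside the resulting countable set.
\end{proof}

\begin{proposition}\label{scalar}
Let $d=\delta+O(1)$. There are sets $S^-\subset S^+$ approximating $\Delta(n^{n-1}d,d/n,\dots,d/n)$, both of cardinality $h^0(E(d))/\rho+O(d^{n-2})$, such that $H^0(E(d))$ degenerates to a space lying between $S^-\otimes\CC^\rho$ and $S^+\otimes\CC^\rho$.
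\end{proposition}

\begin{proof}
Let $f_1,\dots,f_{n-1}$ define $C$, and assume $x_0(P)\ne0$. Choose a frame of $E$ near $P$ and local coordinates $x$ and $y_i=f_i/x_0^n$. First take the terms of lowest degree in $y$. The conormal bundle of $C$ is $\OO_C(-n)^{n-1}$, so the terms of degree $k$ lie in
\[ \bigoplus_{|j|=k}y^jH^0(C,E(d-nk)).\]
This space is zero if $d-nk<0$. After increasing $k_0$, all of it occurs if $d-nk\ge k_0$, since sections on $C$ then extend to $\PP^n$ and can be multiplied by $f^j$.

Next take the terms of lowest degree in $x$. If $d-n|j|\ge k_0$, Lemma~\ref{point} shows that we obtain exactly the spaces $x^iy^j\CC^\rho$ with $0\le i<\nu_{d-n|j|}$. Let $S^-$ be the set of these exponents. There are $O(d^{n-2})$ other values of $j$, and for them $i=O(1)$. Adjoining those exponents gives $S^+$.
\end{proof}

The next lemma changes the shape of the simplex. The degeneration of theta functions in its proof comes from \cite{OpenAI,Tevelev}. The idea of treating one coordinate plane at a time is also due to OpenAI; see \cite[Proposition 8.1]{Ito}. We give a proof because we need a bound on the error in a fixed degree.

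\begin{lemma}\label{thin}
Suppose $S$ approximates $\Delta(A,B,B_3,\dots,B_n)$, where $A\ge2B$, and let $m/2\le B'\le B/2$. There is a set $S'$ approximating $\Delta(AB/B',B',B_3,\dots,B_n)$ with $|S'|=|S|$ and $h(S)\le h(S')$.
\end{lemma}

\begin{proof}
Assume (\ref{e:sandwich}), and call the variables $x,y,w_3,\dots,w_n$. For $0<q<1$, let $\Phi=y^2-(\text{cubic in }x)$ be a Weierstrass equation for the elliptic curve $\CC^*/q^\ZZ$. Let $L(\nu)$ be the space of functions on this curve with a pole of order at most $\nu$ at the origin and no other pole.

Since $A\ge2B$, we may replace $y^{2j}$ by $\Phi^j$ and $y^{2j+1}$ by $y\Phi^j$ in the monomial bases of the two simplices in (\ref{e:sandwich}) without changing their spans. The functions $x$ and $y$ have poles of orders $2$ and $3$. Hence the terms of lowest order in $\Phi$ of the elements of $S$ span a space lying between the two spaces
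\[ \bigoplus_{j,k}\Phi^jw^kL(\lfloor N(j,k)\pm c\rfloor),\qquad N(j,k)=2A\left(1-\frac{2j}B-\sum_l\frac{k_l}{B_l}\right),\]
with $c$ moderate.

For $\nu\ge1$ we have $L(\nu)=\theta^{-\nu}\Theta_\nu$. Here $\Theta_\nu$ is the space of series $\sum c_iu^i$ on $\CC^*$ with $c_{i+\nu}=(-1)^\nu q^ic_i$, and $\theta$ spans $\Theta_1$. There is one basis element of $\Theta_\nu$ for each residue class modulo $\nu$. Fix an irrational $\tau\in(0,1)$, replace $u$ by $q^{1-\tau}u$, and let $q\to0$. The dominant term of each basis element is the one with $(\tau-1)\nu<i<\tau\nu$. In particular $\theta$ tends to a nonzero constant, and $L(\nu)$ tends to the span of these powers $u^i$. Pass to a limit along a subsequence and then to initial monomials. We obtain a set approximating the simplex
\[ \{(i,j,k): j,k\ge0,\ (\tau-1)N(j,k)\le i\le\tau N(j,k)\}.\]

Its slice $k=0$ is the triangle with vertices $(2A(\tau-1),0)$, $(2A\tau,0)$, $(0,B/2)$, and the other slices are dilates of this one. Choose $\tau\in(1/4,1/2)$ and an integer $b$ so that $2A\tau+bB/2$ exceeds $AB/B'$ by less than $1$. Then $b$ is moderate. The substitution $(i,j)\mapsto(i-bj,j)$ moves the apex to the left of the base, since $AB/B'\ge 2A$. Compression along $j$ now gives a triangle with horizontal base of length $2A\tau+bB/2$, and compression along $i$ gives a right triangle. Area is preserved, so the resulting set approximates the required simplex.
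\end{proof}

\section{Splitting fat points}

From now on the coordinates are $x$ and $y=(y_1,y')$, where $y'=(y_2,\dots,y_{n-1})$. For an integer-valued function $\lambda$ of the exponents $j$, let $V(\lambda)$ be the span of the monomials $x^iy^j$ with $0\le i<\lambda(j)$.

\begin{definition}
A \textbf{piece of slope} $\varphi$ is a nondecreasing function $\kappa:\ZZ\to\ZZ$ with $\kappa(0)=0$ and $|\kappa(k)-\varphi k|<1$ for all $k$. A function \textbf{vanishes on the piece} at $(\bar x,\bar y)$ if its coefficient of $(y-\bar y)^j$ vanishes to order at least $\kappa(m-|j|)$ at $\bar x$ whenever $|j|\le m$.
\end{definition}

The piece $\kappa(k)=k$ is a whole fat point. The \emph{length} of a piece is
\begin{equation}\label{e:length}
\sum_{|j|\le m}\kappa(m-|j|)=\varphi\binom{m+n-1}{n}+O(m^{n-1}).
\end{equation}
For a list $\cA$ of pieces, let $h(V;\cA)$ be the dimension of the subspace of $V$ vanishing on these pieces at general points.

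Fix an irrational $\gamma\in(0,1)$. To \emph{cut} a fat point at a rational number $\varphi\in(0,1)$ is to replace it by the two pieces
\[ \kappa^0(k)=\lceil\varphi k-\gamma\rceil,\qquad\kappa^1(k)=k-\kappa^0(k).\]
Their slopes are $\varphi$ and $1-\varphi$, and their lengths add up to the length of the fat point. The next result is in the spirit of the differential Horace method \cite{AH}. Its useful feature is that both pieces end up in general position.

\begin{proposition}\label{split}
Let $1\le g\le r$. Let $\lambda:\NN^{n-1}\to\NN$ have finite support, and suppose that $\lambda(j)\ge\lambda(j+e_1)+g$ whenever $\lambda(j+e_1)>0$. Put $\lambda_i(j_1,j')=\lambda(2j_1+i,j')$ for $i=0,1$.

Cut $g$ of the $r$ fat points at arbitrary rational numbers in $(0,1)$, and put each resulting piece $\kappa^i$ into a list $\cA_i$. Put each of the other fat points, whole, into one of the two lists. Then
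\[ h(V(\lambda))\le h(V(\lambda_0);\cA_0)+h(V(\lambda_1);\cA_1).\]
\end{proposition}

\begin{proof}
Let $f(x)$ be a general polynomial of degree $g$. For $t>0$ put $z=y_1(y_1-f(x))/t$. By the hypothesis on $\lambda$, the formula
\[ F=P(x,z,y')+t^{-\gamma}y_1Q(x,z,y')\]
identifies pairs $(P,Q)\in V(\lambda_0)\oplus V(\lambda_1)$ with elements $F\in V(\lambda)$. We shall place the fat points at positions depending on $t$. We then show that if $(P_t,Q_t)$ vanishes on them and tends to $(P,Q)$ as $t\to0$, then $P$ vanishes on $\cA_0$ and $Q$ vanishes on $\cA_1$, at general points. Taking a limit of the kernels in the Grassmannian gives the result.

Place a whole point of $\cA_0$ at fixed general values of $(x,z,y')$ on the branch $y_1=O(t)$. There $F$ tends to $P$. Place a whole point of $\cA_1$ in the same way on the branch $y_1=f(x)+O(t)$. There $t^\gamma F$ tends to $fQ$. In both cases the limit has the required multiplicity.

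Assign to each point that is cut, say at $\varphi$, its own root of $f$. Near that root expand $P=\sum P_af^a$ and $Q=\sum Q_af^a$, with coefficients that are polynomials in $(z,y')$, and expand $P_t$ and $Q_t$ likewise. Put $u=y_1-f(x)$, so that $y_1=tz/u$ and $f=tz/u-u$. Substitute $u=t^{1-\varphi}e^s$. Then $(s,z,y')$ are local coordinates, and we place the point at $s=0$ with fixed general $(z,y')$. Collecting powers of $u$ gives
\[ F=\sum_{i\in\ZZ}t^{w(i)}H_{i,t}(z,y')e^{is},\qquad w(a)=(1-\varphi)a,\quad w(-b)=\varphi b-\gamma,\]
for $a\ge0$ and $b\ge1$. Here
\[ H_{a,t}\to(-1)^aP_a,\qquad H_{-b,t}\to z^bQ_{b-1},\]
since all other contributions carry a factor $t^\gamma$ or $t^{1-\gamma}$. By Cauchy's estimates, any fixed derivative of $H_{i,t}$ at our point grows at most exponentially in $|i|$, uniformly in $t$.

Let $\partial^j$ denote a derivative in $(z,y')$ at our point, and put $k=m-|j|$. The multiplicity condition says that
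\[ \sum_it^{w(i)}\pi(i)\,\partial^jH_{i,t}=0\]
for every polynomial $\pi$ of degree less than $k$. The weights $w(i)$ are distinct. Let $J_k$ consist of the $k$ indices of least weight. Choosing $\pi$ to vanish at all elements of $J_k$ but one shows that $\partial^jH_{i,t}\to0$ for every $i\in J_k$.

We have $J_k=\{-b,\dots,a-1\}$, where $a+b=k$, $w(a-1)<w(-b-1)$, and $w(-b)<w(a)$, with vacuous comparisons omitted. These inequalities say that $a=\lceil\varphi k-\gamma\rceil$. Thus $P$ vanishes on $\kappa^0$. The sets $J_k$ are nested and $z\ne0$, so we may remove the factors $z^b$ and conclude that $Q$ vanishes on $\kappa^1$.
\end{proof}

\section{Fat points and maximal rank}

We next explain how to bound $h(V;\cA)$. Let $m\le M\le2m$, and regard polynomials of degree at most $M$ in $y$ as forms of degree $M$ on $\PP^{n-1}$. Their monomials are indexed by
\[ \Sigma_M=\{(a_0,\dots,a_{n-1})\in\NN^n:|a|=M\}.\]
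For $e:\Sigma_M\to\ZZ$, we view $V(e)$ as a space of sections on $\CC\times\PP^{n-1}$. Negative values of $e$ are allowed and contribute no monomials. Vanishing on a piece does not depend on the chart of $\PP^{n-1}$. The following two operations do not decrease $h(V(e);\cA)$.

\emph{Sorting.} Fix $i\ge1$. On each line of $\Sigma_M$ along which only $a_0$ and $a_i$ vary, rearrange the values of $e$ to be nondecreasing in $a_0$. This is compression along $y_i$.

\emph{Subtracting a piece at the vertex $k$.} Delete $\kappa$ from $\cA$, and replace $e(a)$ by $e(a)-\kappa(m-M+a_k)$. To justify this, specialize the piece to $x=0$ and the $k$-th coordinate point of $\PP^{n-1}$, impose it, and compress along $x$. This subtracts $\kappa(m-M+a_k)_+$, and subtracting less only enlarges the space. Up to a constant and an error less than one, the operation subtracts the linear function $\varphi a_k$.

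When all the pieces have been subtracted, we are left with a function $e'$ and the bound
\begin{equation}\label{e:bound}
h(V(e);\cA)\le\sum_ae'(a)_+.
\end{equation}
We therefore want the \emph{oscillation} $\max e'-\min e'$ to be small.

For real vectors with sum zero, write $g\preceq v$ if the sum of any $k$ entries of $g$ is at most the sum of the $k$ largest entries of $v$, for all $k$. The next lemma is the type $A$ case of a fact about weights used by Chiriv\`\i, Kumar, and Maffei \cite{CKM}.

\begin{lemma}\label{half}
Let $v$ be an increasing arithmetic progression with sum zero. If $g$ is nondecreasing and $g\preceq2v$, then $g-v\preceq v$.
\end{lemma}

\begin{proof}
Let $J$ be a set of indices. Let $\psi$ be the sequence of slopes of the greatest convex minorant of the partial sums of the indicator function of $J$. Then $\psi$ is nondecreasing, and on each block where it is constant it equals the density of $J$ in that block. Let $J'$ be obtained by reflecting $J$ within each block. Summation by parts and the linearity of $v$ give
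\[ \sum_Jg\le\sum\psi g\le2\sum\psi v=\sum_Jv+\sum_{J'}v.\]
Since $|J'|=|J|$, the lemma follows.
\end{proof}

\begin{lemma}\label{level}
For each integer $\omega\ge2$, there are positive rational numbers $w_1,\dots,w_K$, depending only on $n$ and $\omega$, with $K=O(\log\omega)$ and the following property. If $e$ has oscillation at most $\omega$, then any pieces of slopes $w_1/m,\dots,w_K/m$ can be subtracted, with sortings in between, so that the result has oscillation $O(1)$.
\end{lemma}

\begin{proof}
We ignore constants subtracted from all values of $e$. Fix an integer $L$, to be chosen in terms of $n$. A \emph{round in direction $i$} consists of $L$ steps, with $w=\omega,\omega/2,\dots,\omega/2^{L-1}$ in turn. In each step we sort in direction $i$, subtract a piece of slope $2w/m$ at the vertex $0$, and subtract a piece of slope $w/m$ at each vertex other than $0$ and $i$. Up to a constant and an error less than $n$, these pieces subtract $v_w=w(a_0-a_i)/m$.

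Suppose the oscillation before a round is at most $2\omega$. Consider a line with $N$ points on which $e$ has mean $\bar e$, and put $\theta=N/(M+1)$. On this line write
\[ e=g+f,\qquad g=\theta(e-\bar e),\qquad f=(1-\theta)e+\theta\bar e.\]
Any $k$ entries of $g$ have sum at most $2\omega\theta k(N-k)/N$. The $k$ largest entries of $v_w$ have sum $wk(N-k)/m$. Hence $g\preceq2v_\omega$.

If all entries of $e-g$ lie in an interval, this remains true after $e$ and $g$ are both sorted. Thus we may follow each step by sorting $g$ and subtracting $v_w$ from it, at the cost of widening that interval by $n$ on each side. By Lemma~\ref{half}, the step with parameter $w$ leaves $g\preceq v_w=2v_{w/2}$. At the end $|g|\le2^{2-L}\omega$. So after the round, the values of $e$ on the line lie within
\[ \varepsilon=2^{2-L}\omega+nL\]
of the interval $[\min f,\max f]$.

Let $U$ be an upper bound for $e$, which we raise by $\varepsilon$ after each round, and put $D=U-e$. We have shown that at every point of a line,
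\begin{equation}\label{e:deficit}
D_{\rm new}\ge\max\left(\min_{\rm line}D,\ \frac1{M+1}\sum_{\rm line}D\right).
\end{equation}

The rest is Doeblin's minorization argument. Perform rounds in the directions $1,\dots,n-1$, and then do so a second time. Put $q=\lceil M/n\rceil$, so that $q/(M+1)\ge1/(2n)$, and let
\[ B_i=\{a\in\Sigma_M:a_l<q\text{ for all }l>i\}.\]
Then $B_0$ is a box with $q^{n-1}$ points, and $B_{n-1}=\Sigma_M$. Let $\bar D$ be the initial mean of $D$ on $B_0$. By (\ref{e:deficit}), after the first pass $D\ge(2n)^{1-n}\bar D$ on $B_0$. A line in direction $i$ through a point of $B_i$ either lies in $B_{i-1}$ or meets it in $q$ points. So after the second pass $D\ge b\bar D$ everywhere, where $b=(2n)^{2-2n}$.

The same argument applies to the distance from the lower bound $U-\omega$, and the two initial means add up to $\omega$. The new oscillation is therefore at most $(1-b)\omega+4(n-1)\varepsilon$. Choose $L$ so that $4(n-1)\varepsilon\le b\omega/2$ whenever $\omega$ exceeds a constant depending on $n$. The oscillation then stays below $2\omega$ during the two passes, as we assumed, and it ends at most $(1-b/2)\omega$. Repeat with this new bound in place of $\omega$. After $O(\log\omega)$ repetitions, each using $O(1)$ pieces, we reach the constant.
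\end{proof}

The errors in Section 2 are polynomial in $r$, so $O(\log r)$ thin pieces will remove them. Proposition~\ref{split} can supply a number of pieces proportional to $r$.

\begin{proposition}\label{monomial}
There is a constant $c_0$, depending only on $n$, with the following property. Let $d=\delta+O(1)$, let $S$ approximate $\Delta(n^{n-1}d,d/n,\dots,d/n)$, and put $s=|S|-\ell$. Then $h(S)\le(s+c_0m^{n-1})_+$. If $s\ge c_0m^{n-1}$, then $h(S)=s$.
\end{proposition}

\begin{proof}
Put $\omega=r^{c_1}$, where the integer $c_1$ will be chosen in terms of $n$. Take $w_1,\dots,w_K$ from Lemma~\ref{level}, and let $W$ be their sum. Let $u\in\{1,2\}$ have the parity of $r$, and put
\[ g=2K+u,\qquad\sigma=\frac r2-\frac Wm,\qquad t=\frac{\sigma d}{(2\sigma)^{1/n}}.\]
Then $t/\sigma=m+O_r(1)$, and $g=O(\log r)\le\sigma/2$. Since $\sigma\to r/2$ as $m\to\infty$, the moderate bounds below do not depend on $c_1$.

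\emph{Changing the shape.} Apply Lemma~\ref{thin} to each of the coordinates $y_i$, which is possible once $r^{1/n}>4n$. The product of the edge lengths stays equal to $d^n$. We may thus assume that $S$ satisfies (\ref{e:sandwich}) for the simplex
\[ \Delta(t,\,2t/\sigma,\,t/\sigma,\dots,t/\sigma).\]
Consider the connected solvable group generated by the diagonal torus, the translations of $x$, and the maps $y_1\mapsto y_1+f(x)$ with $\deg f\le g$. It preserves both bounding spaces in (\ref{e:sandwich}), because $g\le\sigma/2$. By Borel's fixed point theorem, we may replace $S$ by a fixed point in the closure of its orbit. Such a space has the form $V(\lambda)$, with $\lambda$ as in Proposition~\ref{split}.

For some moderate $c$, both $\lambda_0(j)$ and $\lambda_1(j)$ are within $c$ of $(t-\sigma|j|)_+$, and both vanish when $\sigma|j|>t+c$. Put
\[ M=\max(m,\lceil(t+c)/\sigma\rceil)=m+O_r(1).\]
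For $|j|\le M$, let $e_i(j)=\lambda_i(j)$ if $\sigma|j|\le t+c$, and let $e_i(j)=\lfloor t-\sigma|j|\rfloor$ otherwise. Then $V(e_i)=V(\lambda_i)$, and $e_i(j)-(t-\sigma|j|)$ is moderate on all of $\Sigma_M$.

\emph{Cutting the points.} For each $\nu\le K$, cut one point at $w_\nu/m$ and one at $1-w_\nu/m$. Cut $u$ more points at $1/2+\eta/m$, where $\eta$ is an integer. Divide the other $r-g$ points equally between $\cA_0$ and $\cA_1$. Each list contains $K$ thin pieces of slopes $w_\nu/m$. The slopes of its other pieces add up to $\sigma\pm u\eta/m$.

Let $s_i$ be $\dim V(e_i)$ minus the total length of $\cA_i$, so that $s_0+s_1=s$. When $\eta=0$, the ratio $(s_0-s_1)/m^{n-1}$ is moderate. By (\ref{e:length}), changing $\eta$ from $0$ changes $s_0-s_1$ by
\[ -\frac{2u\eta}{m}\binom{m+n-1}{n}+O(m^{n-1}).\]
We can therefore choose a moderate $\eta$ for which
\begin{equation}\label{e:balance}
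s_i=s/2+O(m^{n-1})\qquad(i=0,1).
\end{equation}

\emph{Subtracting the pieces.} Subtract from $e_i$, at the vertex $0$, all pieces of $\cA_i$ except the $K$ thin ones. Up to a moderate error this subtracts $\sigma(m-|j|)$, so the result has moderate oscillation. Choose $c_1$ so that $\omega$ bounds this oscillation. Lemma~\ref{level} then produces a function $e_i'$ of oscillation $O(1)$, with no pieces left.

There are $O_r(m^{n-2})$ exponents with $m<|j|\le M$. On them, $e_i(j)$ and all the numbers $\kappa(m-|j|)$ are $O_r(1)$. The total subtracted by a piece does not depend on the vertex, so $\sum e_i'=s_i+O_r(m^{n-2})$. Now (\ref{e:bound}) gives
\[ h(V(e_i);\cA_i)\le(s_i+c_2m^{n-1})_+\]
for a constant $c_2$ depending only on $n$.

Suppose next that $s_i\ge c_2m^{n-1}$. Run the same procedure on $\Sigma_m$, starting with the restriction $\tilde e_i$ of $e_i$ to $|j|\le m$. The final function again has oscillation $O(1)$ and sum $s_i+O_r(m^{n-2})$, so it is nonnegative if $c_2$ is large enough. This time each piece subtracts exactly its length. By (\ref{e:bound}), the pieces impose independent conditions on $V(\tilde e_i)$, and hence on the larger space $V(e_i)$. Thus $h(V(e_i);\cA_i)=s_i$.

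Both assertions now follow from (\ref{e:balance}), Proposition~\ref{split}, and the trivial bound $h(S)\ge s$.
\end{proof}

This brings us to the main theorem.

\begin{theorem}\label{main}
For each $n\ge2$ there are constants $r_0$ and $c$ with the following property. Let $r\ge r_0$, let $m$ be sufficiently large in terms of $n$ and $r$, and let $Z\subset\PP^n$ consist of $r$ general points of multiplicity $m$. For $0\le p\le n$ and $d\in\ZZ$, the restriction map
\[ H^0(\PP^n,\Omega^p(d))\longrightarrow H^0(Z,\Omega^p(d)|_Z)\]
has maximal rank whenever
\[ \left|d-p-\frac pn-\delta\right|\ge c\,r^{-1+1/n}.\]
In all cases its rank is within $cm^{n-1}$ of being maximal.
\end{theorem}

\begin{proof}
Put $\epsilon=d-p-p/n-\delta$, and suppose first that $|\epsilon|\le2$. By Bott's formula,
\[ \frac{h^0(\Omega^p(d))}{\rho}=\frac1{n!}\prod_{\substack{-p\le i\le n-p\\ i\ne0}}(d+i)=\frac1{n!}\left(d-p-\frac pn+\frac{n+1}2\right)^n+O(d^{n-2}).\]
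Also $\ell=(\delta+\frac{n+1}2)^n/n!+O_r(m^{n-2})$. The sets of Proposition~\ref{scalar} therefore satisfy
\[ |S^\pm|-\ell=\frac{\epsilon\,r^{1-1/n}}{(n-1)!}\,m^{n-1}+O_r(m^{n-2}).\]

Take $c>(n-1)!\,c_0$ and apply Proposition~\ref{monomial}. If $\epsilon\le-cr^{-1+1/n}$, restriction is injective on $S^+$. If $\epsilon\ge cr^{-1+1/n}$, it is surjective on $S^-$. In either case Proposition~\ref{scalar} and semicontinuity give the same conclusion for $\Omega^p(d)$. For every $\epsilon$ in our range, the kernel has dimension at most $\rho\,h(S^+)$, which gives the last assertion after we increase $c$.

We may assume that $cr^{-1+1/n}\le1$. Multiplication by a linear form that does not vanish at the points carries injectivity to lower degrees and surjectivity to higher degrees. This covers $|\epsilon|>2$.
\end{proof}

\section{Consequences of maximal rank}

Increase $r_0$ so that $2nc\,r^{-1+1/n}<1$. Call $m$ \emph{exceptional} if the distance from $n\delta$ to the nearest integer is less than $nc\,r^{-1+1/n}$. Suppose that $r$ is not an $n$-th power. Then $n\delta$ is equidistributed modulo $1$ as $m$ varies, and the exceptional multiplicities have density $2nc\,r^{-1+1/n}$.

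\begin{theorem}\label{resolution}
Let $r\ge r_0$, and let $m$ be sufficiently large.
\begin{enumerate}
\item If $m$ is not exceptional, then the Hilbert function of $I$ is given by \emph{(\ref{e:hf})}, and all the graded Betti numbers of $R/I$ are given by \emph{(\ref{e:betti})}.
\item If $m$ is exceptional, then \emph{(\ref{e:hf})} fails in at most one degree. If it holds in every degree, then \emph{(\ref{e:betti})} holds except possibly for one pair $\beta_{p,d},\beta_{p+1,d}$. In any case, each graded Betti number is within $O(m^{n-1})$ of its predicted value.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $z_{p,d}$ be the dimension of the kernel of the map in Theorem~\ref{main}. By the Euler sequence, this kernel is the space of Koszul cycles in $\bigwedge^pR_1\otimes I_{d-p}$. Hence
\begin{equation}\label{e:koszul}
\beta_{p+1,d}(R/I)=z_{p,d}+z_{p+1,d}-\binom{n+1}{p+1}z_{0,d-p-1}.
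\end{equation}
Put $b_{p,d}=h^0(\Omega^p(d))-\binom np\ell$. Maximal rank means that $z_{p,d}=(b_{p,d})_+$. Bott's formula shows that $b_{p,d}\le0$ for $d<\alpha+p$, that $b_{p,d}>0$ for $d>\alpha+p$, and that $b_{p,\alpha+p}=b_p$. For $d>0$, the right side of (\ref{e:koszul}) vanishes when $z$ is replaced by $b$, since the Koszul complex of $R$ is exact in positive degrees. So substituting $z_{p,d}=(b_{p,d})_+$ in (\ref{e:koszul}) gives exactly (\ref{e:betti}).

For $0\le p<n$ and $d\in\ZZ$, the numbers $d-p-p/n$ run once through $\frac1n\ZZ$. The case $p=n$ repeats the case $p=0$, because $\Omega^n=\OO(-n-1)$. Thus Theorem~\ref{main} covers every bundle if $m$ is not exceptional, and all but one bundle otherwise. All the assertions follow from (\ref{e:koszul}).
\end{proof}

The error in part (2) has a constant independent of $r$. By comparison, $b_0-b_n=\binom{\alpha+n-1}{n-1}$ has order $r^{1-1/n}m^{n-1}$.

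\begin{example}
Let $n=3$, and let $m$ be large and not exceptional. Then $\alpha=\lceil\delta\rceil$. According as $\alpha-\delta$ lies in $(0,\frac13)$, $(\frac13,\frac23)$, or $(\frac23,1)$, the minimal free resolution of $I(\alpha)$ is
\begin{gather*}
0\to R(-3)^{-b_3}\to R(-2)^{-b_2}\to R(-1)^{-b_1}\oplus R^{b_0},\\
0\to R(-3)^{-b_3}\to R(-2)^{-b_2}\oplus R(-1)^{b_1}\to R^{b_0},\\
0\to R(-3)^{-b_3}\oplus R(-2)^{b_2}\to R(-1)^{b_1}\to R^{b_0}.
\end{gather*}
For a large set of very general points whose cardinality is not a cube, each shape therefore occurs for nearly a third of the symbolic powers.
\end{example}

These ideals behave quite differently from the ones in \cite{Francisco}.

\begin{corollary}
In the situation of Theorem~\ref{resolution}(1), $I$ is not componentwise linear.
\end{corollary}

\begin{proof}
A componentwise linear ideal has the same Betti numbers as its reverse-lex generic initial ideal \cite{AHH}. In our case that ideal is strongly stable, is generated in the first $n$ variables, and contains all monomials of degree $\alpha+1$ in them. In degree $\alpha$ it contains $b_0\ge2$ of these monomials and omits $-b_n>0$. So it has a linear syzygy in degree $\alpha+1$, and $x_{n-1}^{\alpha+1}$ is a minimal generator. By (\ref{e:betti}), however, $\beta_{2,\alpha+1}(R/I)$ and $\beta_{1,\alpha+1}(R/I)$ are not both nonzero.
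\end{proof}

We also obtain cases of the Fr\"oberg--Iarrobino conjecture \cite{Iarrobino} on powers of general linear forms.

\begin{corollary}
Let $L_1,\dots,L_r\in R$ be general linear forms, with $r$ large in terms of $n$. For all sufficiently large $a$, the formula
\[ \dim\left(R/(L_1^a,\dots,L_r^a)\right)_d=\left(\tbinom{d+n}{n}-r\tbinom{d-a+n}{n}\right)_+\]
holds in all degrees $d\ge a$ but at most one. If $r$ is not an $n$-th power, it holds in all these degrees for a set of exponents $a$ of density $1-O(1/r)$.
\end{corollary}

\begin{proof}
By Emsalem--Iarrobino duality \cite{EI}, the left side is $\dim I_d$ with $m=d-a+1$. For bounded $m$ and large $a$ we have $d\ge rm$, so the conditions are independent. For the other $m$ we apply Theorem~\ref{main} with $p=0$. Up to a constant depending on $n$ and $r$, the difference $d-\delta$ equals $a-(r^{1/n}-1)m$. At most one $m$ makes $|d-\delta|<cr^{-1+1/n}$. If $r^{1/n}$ is irrational, the exponents $a$ for which such an $m$ exists have density $2cr^{-1+1/n}/(r^{1/n}-1)$.
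\end{proof}

\section{The remaining multiplicities}

We have not computed $r_0$ or the lower bound on $m$. Our results also leave one restriction map undecided for each exceptional $m$. When $r$ is an $n$-th power, $n\delta$ is an integer and every $m$ is exceptional, so only part (2) of Theorem~\ref{resolution} applies.

The loss comes from Lemma~\ref{level}, which leaves an error of size $O(1)$ at each of about $m^{n-1}$ exponents. Proving (\ref{e:hf}) for all $m$ by this method would require canceling these errors exactly. For (\ref{e:betti}), one would also need to control the $O(d^{n-2})$ exponents in $S^+\setminus S^-$. It is natural to ask, in addition, whether Theorem~\ref{main} extends to unequal multiplicities when no single point accounts for more than a small fraction of the length.

\end{document}
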